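# The √(log t) law for two-dimensional fluctuating hydrodynamics at fixed coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Landau–Lifshitz Navier–Stokes equation with an ultraviolet cutoff and an arbitrary fixed coupling constant. We prove that its Green–Kubo viscosity is asymptotic to an explicit multiple of $\sqrt{\log t}$, and that its equilibrium fluctuations have a Gaussian limit on the corresponding superdiffusive scale. A tracer particle satisfies a superdiffusive invariance principle, and the ratio of its diffusivity to the viscosity tends to $(\sqrt{17}-1)/2$. Out of equilibrium, we derive the nonlinear Navier–Stokes equation with a viscosity that does not depend on the microscopic one. The viscosity and fluctuation theorems are also proved for the anisotropic KPZ equation.

## 1. Results

Fix $\nu,\kappa,\lambda>0$. Let $\mathbb T_R=(\mathbb R/2\pi R\mathbb Z)^2$ and $V=(2\pi R)^2$. Let $P_N$ be the projection on the Fourier modes $0<|k|\le N$, and let $\Pi$ be the Leray projection. For divergence-free $u=P_Nu$, consider

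$$du=[\nu\Delta u+P_NB(u)]\,dt+\sqrt{2\nu}\,P_N\Pi(-\Delta)^{1/2}dW,\qquad B(u)=-\lambda\Pi(u\cdot\nabla u),\tag{NS}$$

where $W$ is a cylindrical Wiener process. This is the two-dimensional model of Kotitsas, Romito, Yang and Zhu [KRYZ], without their factor $(\log N)^{-1/2}$ in the coupling. We omit the decoupled modes above the cutoff.

A tracer in this fluid solves

$$dX_t=\lambda u(t,X_t)\,dt+\sqrt{2\kappa}\,dW'_t,\qquad X_0=0,$$

in $\mathbb R^2$, with an independent Brownian motion $W'$. We also treat the mean-zero part $h=P_Nh$ of the anisotropic KPZ equation,

$$dh=\big[\nu\Delta h+\lambda P_N\big((\partial_1h)^2-(\partial_2h)^2\big)\big]dt+\sqrt{2\nu}\,P_N\,dW,\qquad u:=(-\Delta)^{1/2}h.\tag{AKPZ}$$

In both models the nonlinearity preserves $\|u\|_{L^2}$ and Lebesgue measure on the finite-dimensional state space. Solutions are therefore global, and the standard Gaussian measure $\mu$ (truncated white noise) is invariant.

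Define the total current by $\mathsf J=\lambda V^{-1/2}\int u^{(1)}u^{(2)}dx$ for (NS), where $u^{(1)},u^{(2)}$ are the components of $u$, and by $\mathsf J=\lambda V^{-1/2}\int((\partial_1h)^2-(\partial_2h)^2)dx$ for (AKPZ). The Green–Kubo coefficient of the stationary solution is

$$D(t)=\nu+\frac1{2t}\,\mathbf E\Big(\int_0^t\mathsf J(u(s))\,ds\Big)^2.$$

Put

$$\nu_*=\frac{\lambda}{\sqrt{8\pi}}\ \text{ for (NS)},\qquad \nu_*=\frac\lambda{\sqrt{2\pi}}\ \text{ for (AKPZ)},\qquad \kappa_*=\frac{\sqrt{17}-1}2\cdot\frac\lambda{\sqrt{8\pi}}.$$

**Theorem 1 (transport coefficients).** Let $N=1$ and let $u$ be stationary. There is $c>0$ such that, as $t\to\infty$, uniformly in $R\ge\sqrt t$,

$$D(t)=\nu_*\sqrt{\tfrac12\log t}\;\big(1+O((\log t)^{-c})\big)$$

for both (NS) and (AKPZ). For the tracer in (NS),

$$\mathbf E|X_t|^2=4\kappa_*\,t\sqrt{\tfrac12\log t}\;\big(1+O((\log t)^{-c})\big).$$

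Moreover, as $\tau\to\infty$ with $R\ge\sqrt\tau$, the process $(2\kappa_*\tau)^{-1/2}(\frac12\log\tau)^{-1/4}X_{\tau t}$ converges in law in $C([0,T],\mathbb R^2)$ to standard Brownian motion.

**Theorem 2 (fluctuations).** Let $R=1$, and let $u^N$ be the stationary solution of (NS) or (AKPZ). As $N\to\infty$, the process $u^N(t/\sqrt{\log N})$ converges in law in $C([0,T],H^{-4})$ to the stationary mean-zero solution of

$$du=\nu_*\Delta u\,dt+\sqrt{2\nu_*}\,\Pi(-\Delta)^{1/2}dW.$$

For (AKPZ), $\Pi$ is omitted.

**Theorem 3 (hydrodynamic limit).** Let $R=1$, and let $v_0$ be smooth, divergence-free and of mean zero. Let $v$ be the global smooth solution of

$$\partial_tv+\lambda\Pi(v\cdot\nabla v)=\frac{\lambda}{\sqrt{8\pi}}\,\Delta v,\qquad v(0)=v_0.$$

Put $a=\sqrt{\log N}$, and write $\mu_\phi$ for the translate of $\mu$ by $\phi$. Start (NS) from $\mu_{aP_Nv_0}$. Then, for every $T$, the relative entropy satisfies

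$$\sup_{t\le T}H\big(\mathrm{Law}(u^N(t/a))\,\big|\,\mu_{aP_Nv(t)}\big)=o(\log N).$$

In particular, $\sup_{t\le T}\mathbf E\|a^{-1}u^N(t/a)-v(t)\|_{H^{-2}}^2\to0$.

No smallness is assumed of $\lambda$ or $v_0$.

### Previous results

The $\sqrt{\log t}$ law was predicted by Wainwright, Alder and Gass [WAG] and by Forster, Nelson and Stephen [FNS]. The constants above are those of the one-loop renormalisation group. The best rigorous results that I know are the following.

* **Two-dimensional fluids.** For a lattice gas, Landim, Ramírez and Yau [LRY] proved that the viscosity diverges at least like $\log\log t$. For (NS), the weak-coupling regime $\lambda\propto(\log N)^{-1/2}$ was studied in [CK], and its Gaussian limit was identified in [KRYZ].
* **AKPZ.** Cannizzaro, Erhard and Toninelli proved the $\sqrt{\log t}$ law up to powers of $\log\log t$, in the sense of Laplace transforms [CET1]. They obtained a scaling limit at weak coupling [CET2].
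* **Tracers.** Logarithmic superdiffusion is known in prescribed velocity fields, either frozen [CHT, CMOW, ABK] or Gaussian and time-dependent [FW].
* **Scaling limits at fixed coupling.** These are known in the different, $(\log t)^{2/3}$ universality class: for stochastic Burgers equations [CMT, CKM] and for the asymmetric exclusion process [M].
* **Hydrodynamic limits.** The derivations of Navier–Stokes with a Green–Kubo viscosity in [EMY, QY] concern lattice gases in dimension three, where that viscosity is finite.

To my knowledge, all three theorems are new.

### Method

In the variable $s=\log(N/|k|)$, the predicted viscosity $\sqrt s$ is a fixed point of $d\mapsto\frac12\int_0^s1/d$. Each application of this map corresponds to one Wiener chaos. The map also has the two-cycles $(c\sqrt s,\,c^{-1}\sqrt s)$. Errors made near the cutoff, where the coupling is not small, therefore need not decay under iteration. We deal with this in three steps.

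1. We prove an a priori estimate that loses only an arbitrarily small power of $\log N$ (Section 3).
2. By pigeonhole, we find a band of frequencies that the corrector hardly uses. The modes above the band then act on those below it as a viscosity. This viscosity is unknown, but it is *the same in every chaos*.
3. With the two-cycles thus excluded, a mixing argument shows that the unknown viscosity is forgotten at larger scales (Section 4).

Several tools are borrowed. Fluctuation–dissipation equations come from [LY, CGT], and the continued-fraction structure from [LQSY]. Splitting the generator by frequency follows [GP, CMT]. Section 6 uses Yau's relative entropy method [Y] with a corrector, as in [EMY].

## 2. The generator

From now on $R\ge1$, $N$ is large and $\Lambda=\log N$. All estimates are uniform in $R$. Fix a small $\delta>0$ and set

$$\mathsf n=\lceil\Lambda^\delta\rceil,\qquad M_0=e^{\mathsf n^2}.$$

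We write $X\preceq Y$ if $X\le\mathsf n^CY$ for large $N$, with an exponent $C$ **independent of $\delta$**. Finitely many such exponents occur, and $\delta$ is chosen small in terms of them and of the constant $c_2$ in Lemma 9. Multiplicative constants may depend on $\delta$.

### Configurations

Write $\hat k=k/|k|$. Expand $u=V^{-1/2}\sum_ku_k\,i\hat k^\perp e^{ik\cdot x}$ for (NS), and $u=V^{-1/2}\sum_ku_ke^{ik\cdot x}$ for (AKPZ). In both cases $u_{-k}=\overline{u_k}$. The indices $k\in R^{-1}\mathbb Z^2$ with $0<|k|\le N$ are called *field modes*. The annihilation and creation operators on $L^2(\mu)$ are $a_k=\partial/\partial u_k$ and $a_k^*=u_k-a_{-k}$. The functions $\prod_k(\eta_k!)^{-1/2}(a_k^*)^{\eta_k}1$ form an orthonormal basis indexed by multisets $\eta$ of modes.

For the tracer we work in $L^2(V^{-1}dx\otimes\mu)$. A factor $e^{-iq\cdot x}$ with $q\ne0$ is recorded as a *tracer mode* $q$, which $a_q^*$ and $a_q$ insert and remove.

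A *configuration* is a finite multiset of modes, of which at most one is a tracer mode. Its *degree* is its cardinality. Its *charge* is the pair (total momentum, number of tracer modes). We write $F(\eta)$ for the coefficients of a function $F$, and $F_n$ for its component of degree $n$. There are finitely many configurations of given charge and degree.

The generator is

$$\mathcal L=-\mathcal S+A_++A_-,\qquad \mathcal S=\sum_k\nu_k|k|^2a_k^*a_k,\qquad A_+=V^{-1/2}\sum_k\sum_{p+q=k}b(p,q)\,a_p^*a_q^*a_k,\qquad A_-=-A_+^*.$$

Here $\nu_k=\nu$ for field modes and $\nu_k=\kappa$ for tracer modes. The inner sum runs over ordered pairs of modes whose charges add up to that of $k$. The symmetric coefficient $b$ is

* the symmetrisation of $\lambda(\hat p^\perp\cdot k)(\hat q\cdot\hat k)$, for (NS);
* $\lambda|k|(\hat p_2\hat q_2-\hat p_1\hat q_1)$, for (AKPZ);
* $\frac\lambda2\,\hat p^\perp\cdot k$, when $p$ is a field mode and $q,k$ are tracer modes.

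To check this, substitute $u_p=a_p^*+a_{-p}$ in the transport part of the generator. This gives components that change the degree by $+1$, $-1$ and $-3$, the first being $A_+$. Antisymmetry forces the second to be $-A_+^*$ and the third to vanish.

In all cases $b$ is real, $|b(p,q)|\le\lambda|k|$, and $\mathcal L$ preserves charge.

Put $e_k=\nu_*|k|^2$ for field modes and $e_k=\kappa_*|k|^2$ for tracer modes. Define the shells $\Sigma_i=(Ne^{-i-1},Ne^{-i}]$, and let $i(k)$ be the index of the shell containing $|k|$. For $p+q=k$ set

$$r=\max(|p|,|q|),\qquad \omega(p,q)=\frac{2\,b(p,q)^2}{V\,e_k\,(e_p+e_q)}.$$

**Lemma 4.** There are an integer $\sigma\ge2$ and $c_0>0$ such that, for $1\le|k|\le N$ and $0\le i\le i(k)-\sigma$,

$$\sum_{p+q=k,\ r\in\Sigma_i}\omega(p,q)=\tfrac12+O(e^{i-i(k)}),\tag{1}$$

and the sum lies in $[\frac14,1]$. If a set $E$ contains at least half of the field modes with $|p|\in\Sigma_i$, then the terms with $p\in E$ contribute at least $c_0$.

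*Proof.* Let $\theta$ be the angle between $p$ and $k$, and let $\theta'$ be the polar angle of $p$. Up to $O(|k|/|p|)$, the ratio $b^2/(\lambda|k|)^2$ equals $\frac14\sin^22\theta$, $\cos^22\theta'$ and $\frac14\sin^2\theta$ in the three cases. Replace $V^{-1}\sum_p$ by $(2\pi)^{-2}\int dp$. Up to $O(e^{i-i(k)})$, the three sums are

$$\frac{\lambda^2}{16\pi\nu_*^2},\qquad\frac{\lambda^2}{4\pi\nu_*^2},\qquad\frac{\lambda^2}{4\pi\kappa_*(\nu_*+\kappa_*)}.$$

Each equals $\frac12$. The angular factors have finitely many zeros. So for large $\sigma$, at least three quarters of the field modes $p$ in the shell satisfy both $r\in\Sigma_i$ and $b^2\ge c|k|^2$. This gives the last claim. ∎

### Norms and basic bounds

We identify a function of configurations with the corresponding diagonal operator. Sums over $k\in\eta$ count multiplicity. For nonempty $\eta$ put

$$\mathcal E(\eta)=\sum_{k\in\eta}e_k,\qquad m(\eta)=\max_{k\in\eta}|k|,\qquad s(\eta)=\log_+\frac N{m(\eta)},\qquad w=\sqrt{1+s}.$$

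Define

$$\|F\|_{\pm1}^2=\langle F,\mathcal E^{\pm1}F\rangle,\qquad\|F\|_\pm^2=\langle F,(\mathcal Ew)^{\pm1}F\rangle,$$

and write $\|F\|$ for the $L^2$ norm. We have $\mathcal S\asymp\mathcal E$, $\|\cdot\|_1\le\|\cdot\|_+$ and $\|\cdot\|_-\le\|\cdot\|_{-1}$. On configurations with $m\ge1$, the reverse inequalities hold with a factor $2\Lambda^{1/4}$.

A *splitting* is a transition $\eta\to\eta'=\eta-\{k\}+\{p,q\}$ with $p+q=k$. Call it *sharp* if $r>2m(\eta)$, and *flat* otherwise. For a set $\mathcal R$ of splittings, let $A_+^{\mathcal R}$ keep only the corresponding matrix elements of $A_+$, and put $A_-^{\mathcal R}=-(A_+^{\mathcal R})^*$. In particular, $A_\pm=A_\pm^\sharp+A_\pm^\flat$.

In a sharp splitting, both $|p|$ and $|q|$ exceed $m(\eta)$. They are thus the two largest modes of $\eta'$, so $\eta'$ determines $\eta$. Hence for every diagonal $W$, the operator $(A_+^\sharp)^*WA_+^\sharp$ is exactly diagonal, with entry

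$$\sum_{k\in\eta}e_k\sum_{p+q=k,\ r>2m(\eta)}\omega(p,q)\,(e_p+e_q)\,W(\eta').\tag{2}$$

**Lemma 5.** Let $F$ have degree at most $4\mathsf n$.

(a) $\|A_\pm^\sharp F\|_-\le C\|F\|_+$.

(b) $\|A_\pm^\flat F\|_{-1}\le C\mathsf n^{2/3}\|F\|_1$.

(c) Let $1\le m_0\le m_1\le N$. Suppose that every splitting in $\mathcal R$ has $m(\eta)\ge m_1$ and $\min(|k|,|p|,|q|)\le m_0$. Then $\|A_\pm^{\mathcal R}F\|_{-1}\le C\mathsf n\sqrt\Lambda\,(m_0/m_1)\|F\|_1$.

In particular, $\|\mathcal LF\|_-\le C\mathsf n\|F\|_+$.

*Proof.* By duality it suffices to treat $A_+$. We use repeatedly that there are at most $CVt^2$ modes with $|p|\le t$. Sharp splittings have $r\le2N$, so (a) follows from (2) and $\int_0^s(1+t)^{-1/2}dt\le2\sqrt{1+s}$.

For any $\mathcal R$, summing over the configuration $\zeta=\eta-\{k\}$ gives

$$\langle G,A_+^{\mathcal R}F\rangle=V^{-1/2}\sum_{\zeta,p,q}\mathbf 1_{\mathcal R}\,b(p,q)\,\overline{(a_pa_qG)(\zeta)}\,(a_{p+q}F)(\zeta).$$

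The sum of $r^2$ over the pairs in $\eta'$ is at most $C\mathsf n\,\mathcal E(\eta')$. Cauchy–Schwarz with the weight $r^2$ therefore gives

$$|\langle G,A_+^{\mathcal R}F\rangle|^2\le C\mathsf n\|G\|_1^2\langle F,\Theta F\rangle,\qquad\Theta(\eta)=\sum_{k\in\eta}\frac{|k|^2}V\sum_{p+q=k}\frac{\mathbf 1_{\mathcal R}}{r^2}.$$

For flat splittings, $|k|/2\le r\le2m(\eta)$. Hence $\Theta\le C\sum_{k\in\eta}|k|^2(1+\log(m(\eta)/|k|))$. Separating the modes with $|k|\le m(\eta)/\mathsf n$ shows that $\Theta\le C\mathcal E\log\mathsf n$, which proves (b).

In (c), a mode with $|k|\le m_0$ contributes at most $Cm_0^2\Lambda$ to $\Theta$. Any other mode contributes at most $Cm_0^2$, because there are at most $CVm_0^2$ admissible pairs. Thus $\Theta\le C\mathsf n\Lambda(m_0/m_1)^2\mathcal E$. ∎

### The corrector theorem

Let $\mathcal F_m$ be the span of the configurations of degree at least two whose modes all satisfy $|k|>m$. Let $Q_m$ be the projection onto it.

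A *source* is an element $J\in\mathcal F_1$ of degree two and fixed charge, with total momentum of size at most $\Lambda$, and with $|J(\eta)|\le C_0V^{-1/2}$ for a fixed constant $C_0$. Each shell contributes $O(1)$ to $\|J\|_{-1}^2$, so $\|J\|_-\le C\Lambda^{1/4}$.

**Theorem 6.** If $\delta$ is small enough, there are $c>0$ and a linear map $J\mapsto\chi$ with the following properties. It preserves charge and commutes with complex conjugation. For every source $J$, the function $\chi$ lies in $\mathcal F_{M_0}$, has degree at most $\mathsf n$, and satisfies:

(i) $\|(\mathcal L\chi)_{\ge2}+J\|_{-1}^2\le\Lambda^{1/3}$;

(ii) $\langle J,\chi\rangle$ and $\langle\chi,\mathcal S\chi\rangle$ both equal $\|J\|_-^2+O(\Lambda^{1/2-c})$;

(iii) $\|(1-Q_{\sqrt{M_0}})(\mathcal L\chi)_{\ge2}\|_{-1}\le M_0^{-1/3}$.

The same holds for $\mathcal L^*$, which is obtained by replacing $b$ with $-b$.

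## 3. An a priori estimate

In this section $m\ge1$ is a fixed infrared cutoff. The estimates are uniform in it.

**Proposition 7.** Let $F\in\mathcal F_m$ have degree at most $3\mathsf n$, and put $g=Q_m\mathcal LF$. Then

$$\|F\|_+\preceq\|F\|_1+\|g_{\ge3}\|_-\qquad\text{and}\qquad\|F\|_+\preceq\|g\|_-.$$

*Proof.* Let $z=\mathsf n^{4/3}$ and $\beta=\frac12-\frac\delta{10}$. For $\alpha\in\{\beta,1-\beta\}$ define the dual norms

$$[F]_\alpha^2=\langle F,\mathcal E(z+s)^\alpha F\rangle,\qquad[F]_{\alpha,*}^2=\langle F,\mathcal E^{-1}(z+s)^{-\alpha}F\rangle.$$

We evaluate (2) for $W=\mathcal E^{-1}(z+s)^{-\alpha}$. There are $O(\log\mathsf n)$ shells that meet the range $2m(\eta)<r\le\mathsf n\,m(\eta)$ or the range $N<r\le2N$, and each contributes $O(\mathcal Ez^{-\alpha})$. On the other shells we use (1) together with

$$\mathcal E(\eta')=(e_p+e_q)\big(1+O(\mathsf n\,m(\eta)^2/r^2)\big).$$

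The relative errors are summable over these shells. The entry (2) is therefore

$$\mathcal E(\eta)\Big[\frac{(z+s(\eta))^{1-\alpha}-z^{1-\alpha}}{2(1-\alpha)}+O(z^{-\alpha}\log\mathsf n)\Big].$$

Since $\log\mathsf n=o(z)$, we obtain

$$[A_+^\sharp F]_{\beta,*}^2\le\frac{[F]_{1-\beta}^2}{2(1-\beta)},\qquad[F]_\beta^2\le2\beta\,[A_+^\sharp F]_{1-\beta,*}^2+2z^\beta\|F\|_1^2.\tag{3}$$

By duality, the first inequality gives $[Q_mA_-^\sharp F]_{1-\beta,*}^2\le[F]_\beta^2/(2(1-\beta))$.

Sharp splittings preserve $\mathcal F_m$. So for $n\ge2$,

$$A_+^\sharp F_n=g_{n+1}-Q_mA_-^\sharp F_{n+2}+\mathcal SF_{n+1}-Q_m\big(A_+^\flat F_n+A_-^\flat F_{n+2}\big).$$

The norm $[\,\cdot\,]_{1-\beta,*}$ is at most $\|\cdot\|_-$ and at most $\mathsf n^{-1/3}\|\cdot\|_{-1}$. Insert the last identity in the second inequality of (3) and apply Lemma 5(b). This gives

$$[F_n]_\beta\le\vartheta\,[F_{n+2}]_\beta+\|g_{n+1}\|_-+C\mathsf n^{1/3}\sum_{j=n}^{n+2}\|F_j\|_1,\qquad\vartheta=\sqrt{\frac\beta{1-\beta}}<1.\tag{4}$$

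Take $\ell^2$ norms in $n$ and absorb the first term on the right. Since

$$\|F\|_+^2\le2\,\mathsf n^{1/10}[F]_\beta^2,\tag{5}$$

the first claim follows. The second follows from the first and from $\|F\|_1^2\le C\,\mathrm{Re}\langle F,-\mathcal LF\rangle\le C\|F\|_+\|g\|_-$. ∎

**Proposition 8.** There is a linear, charge-preserving map $\mathcal G_m$ from the degree-two part of $\mathcal F_m$ to the part of $\mathcal F_m$ of degree at most $\mathsf n$, such that

$$\|Q_m\mathcal L\mathcal G_mJ+J\|_-\le\Lambda^{-10}\|J\|_-,\qquad\|\mathcal G_mJ\|_+\preceq\|J\|_-,\qquad\|J\|_-^2\preceq\mathrm{Re}\langle J,\mathcal G_mJ\rangle.$$

It has a real matrix and commutes with complex conjugation.

*Proof.* Let $J$ have fixed charge and $\|J\|_-=1$. Let $F\in\mathcal F_m$, of degree at most $2\mathsf n$, solve

$$(Q_m\mathcal LF+J)_n=0,\qquad2\le n\le2\mathsf n.$$

This finite linear system is invertible because its symmetric part is $-\mathcal S$. Testing against $F$ gives $\|F\|_1\le C\Lambda^{1/4}$.

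Put $E_n=\sum_{j>n}\langle F_j,\mathcal SF_j\rangle$. For $n\ge2$, testing against $F_{>n}$ and using Lemma 5 gives

$$E_n=\mathrm{Re}\langle F_{n+1},A_+F_n\rangle\le C\|F_n\|_+\|F_{n+1}\|_++C\mathsf n^{2/3}\|F_n\|_1\|F_{n+1}\|_1.$$

Let $j_0=\lceil\log^2\Lambda\rceil$. For $2\le n\le\mathsf n+1$, iterate (4) $j_0$ times. All the terms $g_j$ that appear vanish. Together with (5), this gives

$$\|F_n\|_+^2\le C\mathsf n^{23/30}\sum_{j=n}^{n+2j_0}\|F_j\|_1^2+\Lambda^C\vartheta^{2j_0}.$$

Hence, for $2\le n\le\mathsf n$,

$$E_{n+2j_0+1}\le E_n\le\mathsf n^{4/5}\,(E_{n-1}-E_{n+2j_0+1})+\Lambda^C\vartheta^{2j_0}.$$

Up to the last term, $E$ thus decreases by the factor $(1+\mathsf n^{-4/5})^{-1}$ every $2j_0+2$ steps. Therefore

$$E_{\mathsf n-1}\le\Lambda^C\big(e^{-c\,\mathsf n^{1/5}/j_0}+\vartheta^{2j_0}\big),$$

which is smaller than every power of $\Lambda$.

Set $\mathcal G_mJ=F_{\le\mathsf n}$. Its residual involves only $F_{\mathsf n}$ and $F_{\mathsf n+1}$, so the first bound follows from Lemma 5. The second bound follows from Proposition 7.

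For the third, Lemma 5 gives $1\preceq\|\mathcal G_mJ\|_+$. Since $J$ has degree two, the first estimate of Proposition 7 then gives $1\preceq\|\mathcal G_mJ\|_1$. Finally, $\mathrm{Re}\langle J,\mathcal G_mJ\rangle=\langle\mathcal G_mJ,\mathcal S\mathcal G_mJ\rangle+O(\Lambda^{-9})$. ∎

## 4. Proof of Theorem 6

Define

$$\chi^\circ=\mathcal G_1J,\qquad\chi=Q_{M_0}\chi^\circ,\qquad\ell=\Lambda^{3/4},\qquad\varepsilon=\Lambda^{1/4}\ell^{-1/2}=\Lambda^{-1/8}.$$

By Proposition 8, $\|\chi^\circ\|_+\preceq\Lambda^{1/4}$.

### Step 1. An almost empty band

Let $K=e^{\lceil2\log\Lambda\rceil}$. Consider the disjoint bands $(M/K,M]$, where $M=NK^{-j}$ for an integer $j$ and $\ell\le\log(N/M)\le2\ell$. There are at least $\ell/(2\log K)$ of them. A configuration of degree at most $\mathsf n$ meets at most $\mathsf n$ of them. So for one band, the part of $\chi^\circ$ that has a mode in the band has $\|\cdot\|_+$ norm $\preceq\varepsilon$. Fix this band.

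Call a mode *low* if $1<|k|\le M/K$, and *high* if $|k|>M$. Among the configurations with the charge of $J$ and degree between $2$ and $4\mathsf n$, define two spaces:

* $\mathcal F^0$ is spanned by those with only low modes;
* $\mathcal F^1$ is spanned by those with only low and high modes, at least one being high.

By momentum conservation, a configuration in $\mathcal F^1$ has at least two high modes. Let $P^0,P^1$ be the two projections, and put $F^j=P^j\chi^\circ$ and $J^j=P^jJ$. By Lemma 5,

$$\|\chi^\circ-F^0-F^1\|_+\preceq\varepsilon,\qquad\|Q_1\mathcal L(F^0+F^1)+J\|_-\preceq\varepsilon.\tag{6}$$

Note that $w\ge\sqrt\ell$ on $\mathcal F^0$.

### Step 2. The high modes act as a viscosity

Write configurations as (high part) $\otimes$ (low part). For a low mode $j$, let $J_j=Q_MA_+a_j^*1$ and $\Phi_j=\mathcal G_MJ_j$. By (1), $\|J_j\|_-^2\asymp e_j\sqrt\ell$. Proposition 8 then shows that the real numbers

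$$d(j)=\frac{\nu_j|j|^2+\langle J_j,\Phi_j\rangle}{e_j}\qquad\text{satisfy}\qquad\sqrt\ell\preceq d(j)\preceq\sqrt\ell.\tag{7}$$

Define two maps from $\mathcal F^0$ to $\mathcal F^1$ by $\mathcal J=\sum_jJ_j\otimes a_j$ and $\Phi=\sum_j\Phi_j\otimes a_j$. Two low modes cannot add up to a high one, so

$$P^1\mathcal LP^0=\mathcal J,\qquad P^0\mathcal LP^1=-\mathcal J^*.$$

On $\mathcal F^1$, the low modes contribute at most a fraction $C\mathsf nK^{-2}$ of $\mathcal E$, and they do not affect $w$. So on $\mathcal F^1$ the norms $\|\cdot\|_\pm$ are equivalent to the $\ell^2$ sums, over the low part, of the corresponding norms of the high part. Different $j$ have different charges, so the $\Phi_j$ have disjoint supports. It follows that

$$\|\Phi G\|_+^2\preceq\sqrt\ell\,\|G\|_1^2\le\|G\|_+^2,\qquad\mathcal J^*\Phi=\sum_j\langle J_j,\Phi_j\rangle\,a_j^*a_j.\tag{8}$$

Let $\mathcal L_H=Q_M\mathcal LQ_M\otimes1$. The difference $P^1\mathcal LP^1-\mathcal L_H$ consists of the low part of $\mathcal S$ and of transitions involving a low mode. By Lemma 5(c), its norm from $\|\cdot\|_+$ to $\|\cdot\|_-$ is $\preceq\sqrt\Lambda/K$. The $P^1$ component of (6) therefore reads

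$$\|\mathcal L_HF^1+\mathcal JF^0+J^1\|_-\preceq\varepsilon.$$

By Proposition 8, the function $\Phi F^0+\mathcal G_MJ^1$ satisfies the same bound in place of $F^1$. Apply Proposition 7 with $m=M$ to the difference, separately for each low part. This gives

$$\|F^1-\Phi F^0-\mathcal G_MJ^1\|_+\preceq\varepsilon.\tag{9}$$

Now insert (9) in the $P^0$ component of (6), using Lemma 5 to bound $\mathcal J^*$. Every configuration in the range of $\mathcal J$ contains a low mode, so $\mathcal J^*\mathcal G_MJ^1=0$. The flat terms are small, because

$$\|P^0A_\pm^\flat F^0\|_-\preceq\ell^{-1/4}\|F^0\|_1\le\ell^{-1/2}\|F^0\|_+\preceq\varepsilon.$$

Put $A_0=P^0A_+^\sharp P^0$ and $\mathcal S_0(\eta)=\sum_{k\in\eta}e_kd(k)$. By (8),

$$\|(\mathcal S_0-A_0+A_0^*)F^0-J^0\|_-\preceq\varepsilon.\tag{10}$$

### Step 3. The viscosity $d$ is forgotten

We know nothing about $d$ beyond (7), not even that it is continuous in $j$. Define the integer $i_0\asymp\ell$ by $M/K=Ne^{-i_0}$. For each low mode $k$ and each $i_0\le i<\lfloor\Lambda\rfloor$, define a probability measure $\mathbb P_{i,k}$ on pairs of low modes as follows.

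* If $i\le i(k)-\sigma$, normalise the weights in (1).
* Otherwise, take the pair $(p,-p)$, with $p$ uniform among the field modes with $|p|\in\Sigma_i$.

The second case only serves to define the recursion below for all $k$. Set $d_{i_0}=d$ and

$$d_{i+1}(k)=d_i(k)+\frac12\,\mathbb E_{i,k}\Big[\frac1{\bar d_i(p,q)}\Big],\qquad\bar d_i(p,q)=\frac{e_pd_i(p)+e_qd_i(q)}{e_p+e_q}.\tag{11}$$

**Lemma 9.** There is $c_2\in(0,\frac18]$, independent of $\delta$, such that for all low $k$ and all $i_0\le i\le\lfloor\Lambda\rfloor$,

$$\sqrt i\preceq d_i(k)\preceq\sqrt i,\qquad|d_i(k)-\sqrt i|\preceq\sqrt i\,(\ell/i)^{c_2}.$$

*Proof.* We construct barriers $d_i^-\le d_i\le d_i^+$, starting from $\min d$ and $\max d$. Put $\varrho_i=1-d_i^-/d_i^+$.

Suppose first that at least half of the field modes in shell $i$ have $d_i\ge\frac12(d_i^-+d_i^+)$. Under $\mathbb P_{i,k}$ we have $e_p\asymp e_q$. By Lemma 4, with probability bounded below, $\bar d_i\ge d_i^-+c(d_i^+-d_i^-)$. Hence, for every $k$,

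$$\mathbb E_{i,k}[1/\bar d_i]\le(1-c_1\varrho_i)/d_i^-.$$

In the opposite case, the same argument gives $\mathbb E_{i,k}[1/\bar d_i]\ge(1+c_1\varrho_i)/d_i^+$ for every $k$. Here $c_1\in(0,\frac12]$ depends only on the model. We may therefore take

$$d_{i+1}^+=d_i^++\frac{\alpha_i}{2d_i^-},\qquad d_{i+1}^-=d_i^-+\frac{\alpha_i'}{2d_i^+},$$

where $(\alpha_i,\alpha_i')=(1-c_1\varrho_i,\,1)$ in the first case and $(1,\,1+c_1\varrho_i)$ in the second.

Let $Z_i=d_i^+d_i^-$ and $x_i=d_i^+/d_i^-$. Then

$$Z_{i+1}=Z_i+\frac{\alpha_i+\alpha_i'}2+\frac{\alpha_i\alpha_i'}{4Z_i},\qquad x_{i+1}-1=(x_i-1)\Big(1-\frac{c_1}{2Z_i+\alpha_i'}\Big).$$

By (7), $\ell\preceq Z_{i_0}\preceq\ell$ and $x_{i_0}\preceq1$. The increments of $Z$ lie in $[\frac12,2]$, so $i\preceq Z_i\preceq i$. With $c_2=c_1/4$, the second identity gives

$$x_i-1\le x_{i_0}\Big(\frac{Z_{i_0}+1}{Z_{i_0}+1+2(i-i_0)}\Big)^{c_2}\preceq(\ell/i)^{c_2}.$$

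The first identity now gives $|Z_i-i|\preceq i(\ell/i)^{c_2}$. Both claims follow, since $d_i^\pm=\sqrt{Z_i}\,x_i^{\pm1/2}$. ∎

### Step 4. Solving the low-mode equation

For a configuration in $\mathcal F^0$, let $i(\eta)$ be the shell index of $m(\eta)$, and define

$$\mathcal D(\eta)=\sum_{k\in\eta}e_k\,d_{i(\eta)}(k).$$

By Lemma 9, $\mathcal Ew\preceq\mathcal D\preceq\mathcal Ew$. We claim that, as diagonal operators,

$$\big|\mathcal D-\mathcal S_0-A_0^*\mathcal D^{-1}A_0\big|\preceq\mathcal E.\tag{12}$$

Consider a splitting with $r\in\Sigma_i$, where $i_0\le i\le i(\eta)-\sigma$. It is sharp, and $i(\eta')=i$. By Lemma 9,

$$1\le\frac{\mathcal D(\eta')}{(e_p+e_q)\,\bar d_i(p,q)}\le1+\mathsf n^Ce^{2(i-i(\eta))}.$$

By (1), (2) and (11), shell $i$ thus contributes

$$\sum_{k\in\eta}e_k\big(d_{i+1}(k)-d_i(k)\big)\big(1+O(\mathsf n^Ce^{i-i(\eta)})\big)$$

to the entry of $A_0^*\mathcal D^{-1}A_0$ at $\eta$. Since $d_i\ge1$, the increments are at most $1$, and the errors sum to $\preceq\mathcal E$. The main terms telescope. The remaining shells, at most $\sigma$ in number, contribute $O(\mathcal E)$ both to $A_0^*\mathcal D^{-1}A_0$ and to $\mathcal D-\mathcal S_0$. This proves (12).

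Put

$$U=\mathcal D^{-1/2}A_0\mathcal D^{-1/2},\qquad x=\mathcal D^{1/2}F^0,\qquad y=\mathcal D^{-1/2}J^0.$$

By (12), $U^*U\le1+\mathsf n^C\ell^{-1/2}\le1+1/\mathsf n$. We also have the identity

$$\mathcal D^{1/2}(1+U^*)(1-U)\mathcal D^{1/2}=\mathcal D-A_0^*\mathcal D^{-1}A_0-A_0+A_0^*.$$

Since $\|\mathcal EF^0\|_-\le\ell^{-1/2}\|F^0\|_+\preceq\varepsilon$, it follows from (10) and (12) that

$$\|(1+U^*)(1-U)x-y\|\preceq\varepsilon.$$

The operator $U^*$ lowers the degree, and $U^*y=0$ because $\mathcal F^0$ starts at degree two. On degrees at most $\mathsf n+1$, the inverse of $1+U^*$ is a finite Neumann series of norm at most $C\mathsf n$. Consequently

$$\|x_2-y\|\preceq\varepsilon,\qquad\|x_{n+1}-Ux_n\|\preceq\varepsilon\quad(n\ge2).\tag{13}$$

### Step 5. Conclusion

We have $\|J-J^0\|_-\le C\ell^{1/4}$ and $\langle J^0,\chi^\circ\rangle=\langle y,x_2\rangle$. So (13) gives

$$\big|\langle J,\chi^\circ\rangle-\|y\|^2\big|\preceq\ell^{1/4}\Lambda^{1/4}=\Lambda^{7/16}.$$

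By Lemma 9,

$$\big|\|y\|^2-\|J\|_-^2\big|\preceq\sqrt\ell+\sum_{i_0\le i\le\Lambda}i^{-1/2}(\ell/i)^{c_2}\preceq\Lambda^{1/2-c_2/4}.$$

For small $\delta$, and with $c=c_2/8$, we conclude that

$$\langle J,\chi^\circ\rangle=\|J\|_-^2+O(\Lambda^{1/2-c}).\tag{14}$$

It remains to remove the modes below $M_0$. Write $Q^\perp=1-Q_{M_0}$. The function $Q^\perp J$ involves only modes of size at most $2M_0$, so

$$\|Q^\perp y\|^2\preceq\Lambda^{-1/2}\log M_0\preceq\varepsilon^2.$$

Sharp splittings preserve $\mathcal F_{M_0}$, so $Q^\perp U=Q^\perp UQ^\perp$. By (13),

$$\|Q^\perp x_{n+1}\|\le(1+1/\mathsf n)\|Q^\perp x_n\|+\mathsf n^C\varepsilon.$$

Iterating over $n\le\mathsf n$ gives $\|Q^\perp F^0\|_+\preceq\varepsilon$. Next, $Q^\perp\Phi=Q^\perp\Phi Q^\perp$ and $Q^\perp\mathcal G_MJ^1=0$. Hence (8) and (9) give $\|Q^\perp F^1\|_+\preceq\varepsilon$. With (6) and Lemma 5,

$$\|\chi-\chi^\circ\|_+\preceq\varepsilon,\qquad\|Q_1\mathcal L\chi+J\|_-\preceq\varepsilon.\tag{15}$$

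Claim (ii) follows from (14), (15) and the identity $\langle\chi,\mathcal S\chi\rangle=-\mathrm{Re}\langle\chi,Q_1\mathcal L\chi\rangle$.

For (iii), consider a transition from the support of $\chi$ that creates a mode of size at most $\sqrt{M_0}$ and ends in degree at least two. Both of its configurations contain a mode larger than $M_0$. So Lemma 5(c) applies with $m_0=\sqrt{M_0}$ and $m_1=M_0$, and it gives (iii).

Finally, (15) gives $\|Q_1\mathcal L\chi+J\|_{-1}^2\preceq\Lambda^{1/2}\varepsilon^2=\Lambda^{1/4}$. The part of $(\mathcal L\chi)_{\ge2}$ outside $\mathcal F_1$ is controlled by (iii). This proves (i). ∎

## 5. Proofs of Theorems 1 and 2

Define

$$\Gamma(F,G)=\nu\sum_k|k|^2\,\frac{\partial F}{\partial u_k}\frac{\partial G}{\partial u_{-k}}+\kappa\,\nabla_xF\cdot\nabla_xG,\qquad\Gamma(F)=\Gamma(F,F).$$

The Dynkin martingales $\mathcal M^F$ have brackets $\langle\mathcal M^F,\mathcal M^G\rangle_t=2\int_0^t\Gamma(F,G)\,ds$. The stationary mean of $\Gamma(\overline F,G)$ is $\langle F,\mathcal SG\rangle$.

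We use two standard inequalities. The first is the forward–backward martingale estimate [KLO, Chapter 2]. For the stationary process and a centred polynomial $g$,

$$\mathbf E\sup_{t\le T}\Big|\int_0^tg\,ds\Big|^2\le CT\|g\|_{-1}^2.\tag{16}$$

The second is Gaussian hypercontractivity [J, Chapter 5]. A polynomial $g$ of degree $n$, possibly vector-valued, satisfies $\|g\|_{L^p}\le p^{n/2}\|g\|$ for $p\ge2$. The tracer functions used below are invariant under joint translations of $x$ and $u$, so for them we apply this at fixed $x$.

Call a quantity *negligible* if it is $O(\Lambda^{C\mathsf n}M_0^{-c})$ for some $C,c>0$. Since $\log M_0=\mathsf n^2$, a negligible quantity is smaller than every power of $\Lambda$.

**Lemma 10.** Let $\chi,\chi'$ be correctors from Theorem 6, of total momentum zero in the tracer case. For the stationary process and fixed $T$, the following random variables have negligible $L^2$ norms:

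$$\sup_{t\le T}|\chi(t)|,\qquad\sup_{t\le T}\Big|\int_0^t\big(\Gamma(\chi,\chi')-\mathbf E\,\Gamma(\chi,\chi')\big)\,ds\Big|.$$

*Proof.* By Theorem 6(ii), $\|\chi\|_1\le C\Lambda^{1/4}$, and hence $\|\chi\|\le\Lambda/M_0$. Also $\|\mathcal L\chi\|\le N^C$. Treat real and imaginary parts separately, and let $p$ be an even integer in $[\Lambda,\Lambda+2]$. Apply Itô's formula to $\chi^p$, followed by the inequalities of Doob and Hölder and by hypercontractivity. This gives

$$\mathbf E\sup_{t\le T}\chi(t)^p\le N^C(2p)^{p\mathsf n}(\Lambda/M_0)^{p-2}.$$

Taking the $p$-th root proves the first claim.

Every nonempty configuration in $\Gamma(\chi,\chi')$ contains a field mode larger than $M_0$. By hypercontractivity, $\|\Gamma(\chi,\chi')\|\le C^{\mathsf n}\Lambda$. So the centred function has negligible $\|\cdot\|_{-1}$ norm, and (16) applies. ∎

### Proof of Theorem 1

Let $\tau$ be the large time and put $N=\sqrt\tau$. The scaling $u\mapsto Nu(N^2t,Nx)$, $X\mapsto N^{-1}X_{N^2t}$ maps the model with cutoff $1$ on $\mathbb T_R$ to the model with cutoff $N$ on $\mathbb T_{R/N}$. It leaves $\nu,\kappa,\lambda$ unchanged and turns $D(\tau)$ into $D(1)$. Here $R/N\ge1$ and $\Lambda=\frac12\log\tau$. We work with the rescaled model.

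The current $\mathsf J$ equals $-\lambda V^{-1/2}\sum_p\hat p_1\hat p_2|u_p|^2$ for (NS), and $\lambda V^{-1/2}\sum_p(\hat p_1^2-\hat p_2^2)|u_p|^2$ for (AKPZ). It is centred by lattice symmetry. The function $J=Q_1\mathsf J$ is a source, and $\|\mathsf J-J\|\le C$. The Riemann sums in the proof of Lemma 4 give $\|J\|_-^2=\nu_*\sqrt\Lambda+O(1)$.

There is no mode of momentum zero, so $\mathcal L\chi$ has no component of degree one. Dynkin's formula, Theorem 6(i), (16) and Lemma 10 give

$$\Big\|\sup_{t\le T}\Big|\int_0^t\mathsf J\,ds-\mathcal M_t^\chi\Big|\,\Big\|_{L^2}\le C\Lambda^{1/6}.\tag{17}$$

By Theorem 6(ii), $\mathbf E(\mathcal M_1^\chi)^2=2\nu_*\sqrt\Lambda+O(\Lambda^{1/2-c})$. This proves the formula for $D$.

For the tracer, translation invariance lets us take $X_0$ uniform on the torus without changing the law of $X-X_0$. The pair $(X,u)$ is then stationary. For a unit vector $e$, apply the same argument to $\mathsf J=\lambda e\cdot u(x)$. This function has degree two and total momentum zero, and now $\|J\|_-^2=\kappa_*\sqrt\Lambda+O(1)$.

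By (17), $e\cdot(X_t-X_0)=\mathcal M_t^\chi+O_{L^2}(\Lambda^{1/6})$ uniformly on $[0,T]$. This gives the mean-square displacement. By Lemma 10, $\Lambda^{-1/2}\langle\mathcal M^\chi\rangle_t\to2\kappa_*t$. Since $\chi$ is linear in $e$, polarisation and the martingale functional central limit theorem give the invariance principle. ∎

### Proof of Theorem 2

Let $R=1$ and $a=\sqrt\Lambda$. For $|k|\le\Lambda$, the function $|k|^{-1}Q_1A_+u_k$ is a source. By (1), $\|Q_1A_+u_k\|_-^2=\nu_*|k|^2(a+O(1))$. Also $\|(1-Q_1)A_+u_k\|_{-1}\le C|k|$.

Let $\chi_k$ be the corrector of $Q_1A_+u_k$, and put $F_k=u_k+\chi_k$. The degree-one part of $\mathcal L\chi_k$ is $-\langle A_+u_k,\chi_k\rangle u_k$. Theorem 6 therefore gives

$$\mathcal LF_k=-\gamma_ku_k+g_k,\qquad\gamma_k=a\nu_*|k|^2(1+o(1)),\qquad\|g_k\|_{-1}^2\le C|k|^2\Lambda^{1/3},\tag{18}$$

where $g_k=(\mathcal L\chi_k)_{\ge2}+A_+u_k$. Moreover, $\Gamma(F_k,F_j)=\nu|k|^2\mathbf 1_{j=-k}+\Gamma(\chi_k,\chi_j)$, and

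$$\mathbf E\,\Gamma(F_k,F_j)=a\nu_*|k|^2(1+o(1))\,\mathbf 1_{j=-k}.\tag{19}$$

Put $Y_k(t)=u_k(t/a)$. By Dynkin's formula, (16) and Lemma 10,

$$Y_k(t)=Y_k(0)-\frac{\gamma_k}a\int_0^tY_k\,ds+\mathcal M_{t/a}^{F_k}+O_{L^2}\big(|k|\Lambda^{-1/12}\big),\tag{20}$$

uniformly on $[0,T]$.

By (19) and Lemma 10, the brackets of these martingales converge to $2\nu_*|k|^2t\,\mathbf 1_{j=-k}$. The martingale central limit theorem shows that any finite family of them converges, jointly with the initial data, to Brownian motions independent of those data. The solution of (20) depends continuously on its inputs. So every finite family of the $Y_k$ converges to the claimed Ornstein–Uhlenbeck processes.

Finally, $\mathbf E\sup_{t\le T}|Y_k|^2\le C|k|^4$ for all $k$. For $|k|\le\Lambda$ this follows from (20). For $|k|>\Lambda$ it follows from Dynkin's formula for $u_k$, (16), and $\|\mathcal Lu_k\|_{-1}^2\le C|k|^2\Lambda$. The Fourier tails are thus uniformly small in $C([0,T],H^{-4})$. ∎

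## 6. Proof of Theorem 3

Let $f_t$ be the density of $u^N(t/a)$ with respect to $\mu$. Write $\mathbb E_t$ for expectation under $f_t\mu$, and $(\cdot,\cdot)$ for the inner product of $L^2(\mathbb T_1)$. Put $H_t=\int f_t\log f_t\,d\mu$ and $I_t=\int\Gamma(f_t)/f_t\,d\mu$.

The density solves $\partial_tf=a^{-1}\mathcal L^*f$. Hence

$$\|f_t\|\le\|f_0\|\le e^{C\Lambda},\qquad H_t+a^{-1}\int_0^tI_s\,ds=H_0\le C\Lambda.\tag{21}$$

The entropy identity is justified by cutting off with functions of $\|u\|_{L^2}$, which the transport part of the generator annihilates.

### Transferring equilibrium estimates

Let $G$ be a polynomial of degree at most $3\mathsf n$. Hölder's inequality with exponent $\Lambda$, hypercontractivity and (21) give

$$\mathbb E_t|G|\le\|G\|_{L^\Lambda}\|f_t\|^{2/\Lambda}\le\Lambda^{C\mathsf n}\|G\|.$$

In the same way, a real polynomial $\psi$ of degree at most $3\mathsf n$ satisfies

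$$\mathbb E_t\Gamma(\psi)\le\Lambda^{C\mathsf n}\|\psi\|_1^2.\tag{22}$$

Integration by parts gives

$$|\mathbb E_t\,\mathcal S\psi|=\Big|\int\Gamma(\psi,f_t)\,d\mu\Big|\le I_t^{1/2}\big(\mathbb E_t\Gamma(\psi)\big)^{1/2}.\tag{23}$$

Let $M_1=\sqrt{M_0}$. Suppose that the polynomials $G_t$ have degree at most $3\mathsf n$, depend only on modes larger than $M_1$, and satisfy $\|G_t\|\le\Lambda^{C\mathsf n}$. Take $\psi=\mathcal S^{-1}(G_t-\mu(G_t))$, so that $\|\psi\|_1\le C\|G_t\|/M_1$. Then (21)–(23) show that

$$\int_0^T|\mathbb E_tG_t-\mu(G_t)|\,dt\quad\text{is negligible.}\tag{24}$$

### The corrected test function

Fix $k_0$ and put $\varphi=P_{k_0}v$. We let $N\to\infty$ first and $k_0\to\infty$ afterwards. Since $v$ is smooth, $\|\nabla\varphi\|_\infty\le C_v$ on $[0,T]$, with $C_v$ independent of $k_0$. Also

$$\epsilon(k_0):=\sup_{t\le T}\big(\|v-\varphi\|_{L^2}+\|\nu_*\Delta\varphi+B(\varphi)-\partial_t\varphi\|_{L^2}\big)\longrightarrow0\qquad(k_0\to\infty).$$

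Let $\chi_k^*$ be the correctors of Section 5 constructed for $\mathcal L^*$. Define

$$\chi_\varphi=\sum_k\overline{\varphi_k}\,\chi_k^*,\qquad F_\varphi=(u,\varphi)+\chi_\varphi,\qquad g_\varphi=(\mathcal L^*\chi_\varphi)_{\ge2}-(B(u),\varphi).$$

The quantities $\mathbb E_t|\chi_\varphi|$ and $\mathbb E_t|\chi_{\partial_t\varphi}|$ are negligible. The entropy inequality gives $\mathbb E_t|u_k|\le Ca$. By (18), (19) and (24), applied to $\mathcal L^*$,

$$\mathbb E_t\mathcal L^*F_\varphi=a\nu_*\mathbb E_t(u,\Delta\varphi)+\mathbb E_tg_\varphi+o(\Lambda),\qquad\mathbb E_t\Gamma(F_\varphi)=a\nu_*\|\nabla\varphi\|_{L^2}^2+o(a).\tag{25}$$

Here and below, errors in time-dependent identities are measured in $L^1(0,T)$.

Let $N_1=\Lambda^{1/3}$ and $J^<=(B(P_{N_1}u),\varphi)$. We claim that

$$\mathbb E_tg_\varphi=-\mathbb E_tJ^<+o(\Lambda).\tag{26}$$

Write $g_\varphi+J^<=g^{(1)}+g^{(2)}+g^{(3)}$, where

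$$g^{(1)}=Q_{M_1}g_\varphi,\qquad g^{(2)}=(1-Q_{M_1})(\mathcal L^*\chi_\varphi)_{\ge2},\qquad g^{(3)}=J^<-(1-Q_{M_1})(B(u),\varphi).$$

Put $\psi_j=\mathcal S^{-1}g^{(j)}$. We show that $\int_0^T\mathbb E_t\Gamma(\psi_j)\,dt\le C\Lambda^{1/3}$ for each $j$, with $C$ depending on $k_0$.

* For $j=1$, the function $\Gamma(\psi_1)$ depends only on modes larger than $M_1$. Its $\mu$-mean is $O(\Lambda^{1/3})$ by (18), and (24) applies.
* For $j=2$, use Theorem 6(iii) and (22).
* For $j=3$, the function $g^{(3)}$ is a quadratic form with bounded coefficients. It involves only pairs with $|p+q|\le k_0$ and $N_1/2<|p|,|q|\le2M_1$. Hence $\Gamma(\psi_3)\le CY$, where $Y=\sum_{N_1/2<|p|\le2M_1}|u_p|^2/|p|^2$. The entropy inequality applied to $N_1^2Y/16$ gives $\mathbb E_tY\le16H_t/N_1^2+C\log M_1\le C\Lambda^{1/3}$.

By (21), $\int_0^TI_t\,dt\le C\Lambda^{3/2}$. So (23) bounds the error in (26) by $C\Lambda^{3/4+1/6}=o(\Lambda)$, as claimed.

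### The Gronwall argument

Let

$$h_t=H(f_t\mu\,|\,\mu_{a\varphi})=H_t-a\,\mathbb E_t(u,\varphi)+\tfrac12a^2\|\varphi\|_{L^2}^2,\qquad\tilde h_t=h_t-a\,\mathbb E_t\chi_\varphi.$$

The difference $\tilde h_t-h_t$ is negligible. Put $y=P_{N_1}u-a\varphi$. Then

$$\frac{d\tilde h_t}{dt}=-a^{-1}I_t-\mathbb E_t\mathcal LF_\varphi-a\,\mathbb E_t(y,\partial_t\varphi)+o(1).$$

We have $-\mathcal L=2\mathcal S+\mathcal L^*$, and (23) gives $2\,\mathbb E_t\mathcal SF_\varphi\le a^{-1}I_t+a\,\mathbb E_t\Gamma(F_\varphi)$. With (25) and (26), this yields

$$\frac{d\tilde h_t}{dt}\le a\,\mathbb E_t(y,\nu_*\Delta\varphi-\partial_t\varphi)-\mathbb E_tJ^<+o(\Lambda).$$

By incompressibility,

$$J^<=(B(a\varphi+y),\varphi)=-a\,(B(\varphi),y)+\lambda\,(y\cdot\nabla\varphi,y).$$

Therefore

$$\frac{d\tilde h_t}{dt}\le(1+\lambda C_v)\,\mathbb E_t\|y\|_{L^2}^2+\epsilon(k_0)^2\Lambda+o(\Lambda).$$

Under $\mu_{a\varphi}$, the vector $y$ is a standard Gaussian of dimension $O(N_1^2)=o(\Lambda)$. The entropy inequality gives $\mathbb E_t\|y\|_{L^2}^2\le4h_t+o(\Lambda)$. Since $h_0\le\epsilon(k_0)^2\Lambda$, Gronwall's lemma yields

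$$\limsup_{N\to\infty}\ \Lambda^{-1}\sup_{t\le T}h_t\le C\,\epsilon(k_0)^2,$$

with $C$ independent of $k_0$.

The entropy inequality for the linear function $-a(u-a\varphi,\,P_Nv-\varphi)$ gives

$$H(f_t\mu\,|\,\mu_{aP_Nv})\le2h_t+\epsilon(k_0)^2\Lambda.$$

Letting $k_0\to\infty$ proves the entropy estimate of Theorem 3. The convergence in $H^{-2}$ follows by applying the entropy inequality to $\frac14\|u-aP_Nv\|_{H^{-2}}^2$, whose exponential moment under $\mu_{aP_Nv}$ is bounded uniformly in $N$. ∎

## References

[ABK] S. Armstrong, A. Bou-Rabee, T. Kuusi, *Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift*, arXiv:2404.01115.

[CET1] G. Cannizzaro, D. Erhard, F. Toninelli, *The stationary AKPZ equation: logarithmic superdiffusivity*, Comm. Pure Appl. Math. 76 (2023).

[CET2] G. Cannizzaro, D. Erhard, F. Toninelli, *Weak coupling limit of the anisotropic KPZ equation*, Duke Math. J. 172 (2023).

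[CGT] G. Cannizzaro, M. Gubinelli, F. Toninelli, *Gaussian fluctuations for the stochastic Burgers equation in dimension d ≥ 2*, Comm. Math. Phys. 405 (2024).

[CHT] G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli, *√(log t)-superdiffusivity for a Brownian particle in the curl of the 2d GFF*, arXiv:2106.06264.

[CK] G. Cannizzaro, J. Kiedrowski, *Stationary stochastic Navier–Stokes on the plane at and above criticality*, Stoch. PDE Anal. Comput. 12 (2024).

[CKM] G. Cannizzaro, T. Klose, Q. Moulard, *Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension*, arXiv:2601.05945.

[CMOW] G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang, *The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off*, Ann. Probab. (2025).

[CMT] G. Cannizzaro, Q. Moulard, F. Toninelli, *Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension*, arXiv:2501.00344.

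[EMY] R. Esposito, R. Marra, H.-T. Yau, *Navier–Stokes equations for stochastic particle systems on the lattice*, Comm. Math. Phys. 182 (1996).

[FNS] D. Forster, D. Nelson, M. Stephen, *Large-distance and long-time properties of a randomly stirred fluid*, Phys. Rev. A 16 (1977).

[FW] G. L. Feltes, H. Weber, *Brownian particle in the curl of 2-d stochastic heat equations*, arXiv:2211.02194.

[GP] M. Gubinelli, N. Perkowski, *The infinitesimal generator of the stochastic Burgers equation*, Probab. Theory Related Fields 178 (2020).

[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[KLO] T. Komorowski, C. Landim, S. Olla, *Fluctuations in Markov Processes*, Springer, 2012.

[KRYZ] S. Kotitsas, M. Romito, Z. Yang, X. Zhu, *Gaussian fluctuations for the stochastic Landau–Lifshitz Navier–Stokes equation in dimension d ≥ 2*, arXiv preprint, December 2025.

[LQSY] C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau, *Superdiffusivity of asymmetric exclusion process in dimensions one and two*, Comm. Math. Phys. 244 (2004).

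[LRY] C. Landim, J. Ramírez, H.-T. Yau, *Superdiffusivity of two dimensional lattice gas models*, arXiv:math/0505090.

[LY] C. Landim, H.-T. Yau, *Fluctuation–dissipation equation of asymmetric simple exclusion processes*, Probab. Theory Related Fields 108 (1997).

[M] Q. Moulard, *Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process*, arXiv:2610.18847.

[QY] J. Quastel, H.-T. Yau, *Lattice gases, large deviations, and the incompressible Navier–Stokes equations*, Ann. of Math. 148 (1998).

[WAG] T. Wainwright, B. Alder, D. Gass, *Decay of time correlations in two dimensions*, Phys. Rev. A 4 (1971).

[Y] H.-T. Yau, *Relative entropy and hydrodynamics of Ginzburg–Landau models*, Lett. Math. Phys. 22 (1991).
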